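# Exponential equidistribution of random walks on simple homogeneous spaces without arithmeticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a non-compact simple Lie group, $\Lambda$ a lattice, and $\mu$ a Zariski-dense probability measure on $G$ with an exponential moment. We prove that the $\mu$-walk on $G/\Lambda$ equidistributes exponentially fast, the only obstructions being the cusps and the finite orbits. We assume nothing about the entries of the matrices in the support of $\mu$, and $\Lambda$ need not be arithmetic. The lattice is arbitrary unless $G$ is locally $\mathrm{SL}_2(\mathbb R)$, where we ask that it have algebraic traces. We also prove that a lattice is arithmetic as soon as some Zariski-dense subgroup has infinitely many finite orbits on $G/\Lambda$.

## 1. Introduction

Let $G$ be a connected non-compact real Lie group with finite centre and simple Lie algebra $\mathfrak g$. Let $\Lambda<G$ be a lattice and $X=G/\Lambda$, with base point $x_0$ and Haar probability measure $m_X$. A right-invariant Riemannian metric on $G$ induces a distance on $X$.

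Call a probability measure $\mu$ on $G$ *admissible* if $\int\|\mathrm{Ad}\,g\|^\epsilon d\mu<\infty$ for some $\epsilon>0$ and the group $\Gamma$ generated by its support is Zariski dense in the adjoint representation. Write $\mu^n$ for the convolution powers. For $\beta\in(0,1]$, put
$$W_R=\{x\in X:|\Gamma x|\le R\},\qquad \mathcal W_\beta(\nu,\nu')=\sup_{\|f\|_{C^{0,\beta}}\le1}|\nu(f)-\nu'(f)|.$$

### Previous results

Benoist and Quint [BQ1, BQ3] proved that the walk started on an infinite orbit equidistributes, in Cesàro average and along almost every path. Their proof gives no rate. On tori, a rate was obtained by Bourgain, Furman, Lindenstrauss and Mozes [BFLM].

Kim and Kogler [KK] proved a logarithmic diameter bound on $X$ for dense subgroups with algebraic entries. They noted that such bounds are expected without algebraicity, and that error rates in the Benoist–Quint theorems were open.

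The strongest results are due to Bénard and He [BH1, BH2]. They proved exponential equidistribution for initial distributions of positive dimension. For a deterministic starting point they proved convergence, and they obtained the conclusion of Theorem A below under three assumptions: $\Lambda$ is arithmetic, $\mu$ is finitely supported, and $\mu$ is algebraic with respect to $\Lambda$ [BH2, Theorem 1.3]. They call the removal of such arithmetic restrictions a well-known open question; see also [BZ]. In [BH1] they suggest that it could be as hard as the corresponding spectral gap problem for compact groups.

### New results

**Theorem A.** *Let $\mu$ be admissible. Assume one of the following:*

* (a) *$\mathfrak g\not\cong\mathfrak{sl}_2(\mathbb R)$;*
* (b) *$\mathfrak g\cong\mathfrak{sl}_2(\mathbb R)$, and the elements of $\mathrm{Ad}\,\Lambda$ have algebraic traces;*
* (c) *$\mathfrak g\cong\mathfrak{sl}_2(\mathbb R)$, $\Gamma$ is dense, and $\mathrm{Ad}\,\Gamma$ has algebraic entries in some basis.*

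*Then for each $\beta\in(0,1]$ there is $L>0$ such that, for all $x\in X$ and $R\ge2$,*
$$\mathcal W_\beta(\mu^n*\delta_x,m_X)\le R^{-1}$$
*whenever*
$$n\ge L\Big(\log R+\operatorname{dist}(x,x_0)+\log^+\frac1{\operatorname{dist}(x,W_{R^L})}\Big).$$
*The last term is $0$ if $W_{R^L}$ is empty.*

This is new already for a walk driven by two matrices on $\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$. The next theorem needs none of (a)–(c).

**Theorem B.** *If a Zariski-dense subgroup of $G$ has infinitely many finite orbits on $G/\Lambda$, then $\Lambda$ is arithmetic.*

When the subgroup is $\Lambda$ itself, this is Margulis's commensurator criterion for simple groups.

**Corollary C.**

1. *In the setting of Theorem A, suppose that $\Gamma$ has no finite orbit, as happens when $\Gamma$ is dense. Then for all $x$ and $n$,*
$$\mathcal W_\beta(\mu^n*\delta_x,m_X)\le4e^{\operatorname{dist}(x,x_0)-n/L}.$$
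*Moreover, for every $x$ and every bounded Hölder function $f$, almost surely*
$$\frac1N\sum_{j<N}f(g_j\cdots g_1x)=m_X(f)+o(N^{-1/2}\log N).$$
2. *In the setting of Theorem A, suppose that $\Lambda$ is not arithmetic. Then $\mathcal W_\beta(\mu^n*\delta_x,m_X)\ll_x e^{-n/L}$ for every $x$ with infinite orbit.*
3. *Assume (a) or (b), and let $S$ be any set generating a dense subgroup of $G$. There is $L$ such that, for $r\le1/2$ and $n\ge L(\log r^{-1}+\operatorname{dist}(x,x_0))$, the set $S^nx$ is $r$-dense in the ball $B(x_0,\log r^{-1})$.*

We do not treat general $\mu$ for Fuchsian lattices with a transcendental trace, and we say nothing about compact $G$. The constant $L$ comes from a compactness argument and is not explicit.

### Method

By the work of Bénard and He, it suffices to show that a walk starting away from small finite orbits cannot put subexponentially large mass on a superexponentially small ball. Suppose that it does.

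* In §3 we extract finite subsets of $X$ that are almost invariant, up to superexponentially small errors.
* In §4 we show that most pairs of points in such a set are almost in rational position. This gives rational approximations to the generators of the walk, possibly of very large height.
* In §5 we show that almost invariance forces these heights to be bounded. So the walk was algebraic after all.
* In §6 we show that the sets lie near finite orbits. For non-arithmetic $\Lambda$ this is a superrigidity argument.

Rational approximation is the usual mechanism of closing lemmas [EMV, BH1]. Summing local estimates over all places, as in §5, is in the spirit of [Br]. In §6 we take limits of measures on projective bundles, as in [BFMS], and use Margulis's centralizer argument [Ma]. Solan [So] used the method of [BFMS] to prove a related gap theorem for $\mathrm{SL}_2(\mathbb R)$-orbits in non-arithmetic quotients of $\mathrm{SL}_2(\mathbb C)$.

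## 2. Preliminaries

### Notation

Until §7 we assume that $G$ has trivial centre. Let $\mathbb F=\mathbb C$ if $\mathfrak g$ is a complex Lie algebra, and $\mathbb F=\mathbb R$ otherwise. Put $d=\dim_{\mathbb F}\mathfrak g$ and identify $G$ with $\mathrm{Aut}_{\mathbb F}(\mathfrak g)^\circ\subset\mathrm{GL}_d(\mathbb F)$. Its Zariski closure $\mathbf G$ over $\mathbb F$ is connected, absolutely simple and absolutely irreducible. By Burnside's theorem, every Zariski-dense subgroup spans $M_d(\mathbb F)$. Such a subgroup also contains a finitely generated Zariski-dense subgroup, and an element with unbounded powers.

Let $K\subset\mathbb F$ be the field generated by the traces of $\Lambda$. It is finitely generated. By Vinberg [Vi], we can choose a basis of $\mathfrak g$ in which the structure constants and the entries of $\Lambda$ lie in $K$. Put $G_K=G\cap\mathrm{GL}_d(K)$. Under (a) or (b), $K$ is a number field. In case (a) this is a classical consequence of rigidity [GR, Ra].

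Let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$. Then $g$ is $\|g\|$-bi-Lipschitz on $X$. Put $|x|=\min\{\|g\|:x=g\Lambda\}$. We have $\mathrm{inj}(x)\gg|x|^{-1}$ and $1+\log|x|\asymp1+\operatorname{dist}(x,x_0)$.

### Quoted results

In (F1), (F2) and (F5), $\mu$ is any admissible measure.

**(F1) Expansion** [EM, §4]. Let $V$ be a finite-dimensional representation of $G$ without nonzero fixed vectors. For small $\alpha>0$ there is $c>0$ such that $\int\|g\xi\|^{-\alpha}d\mu^n(g)\ll e^{-cn}\|\xi\|^{-\alpha}$ for all nonzero $\xi\in V$.

**(F2) Recurrence** [EM, BQ2]; see also [KK, BH1]. There are $u:X\to[1,\infty)$ and $c,C>0$ such that
$$|x|^c\ll u(x),\qquad u(gx)\ll\|g\|^Cu(x),\qquad\int u(gx)\,d\mu^n(g)\ll1+e^{-cn}u(x).$$

**(F3) Measure rigidity** [BQ1]. An atomless probability measure on $X$ invariant under a Zariski-dense subgroup equals $m_X$.

**(F4) Spectral gap** [Sh, Theorem C]. If a unitary representation $\pi$ of $G$ has no almost invariant vectors, and a probability measure $\eta$ is not supported on a closed amenable subgroup, then $\pi(\eta)$ has spectral radius less than $1$. In particular, if a Zariski-dense subgroup has almost invariant vectors in a unitary representation of $G$, then so does $G$.

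**(F5) Positive dimension implies equidistribution** [BH2, Theorem 1.2]. Here finite centre is allowed. Given $\beta,\kappa\in(0,1]$, there is $\epsilon>0$ such that the following holds for small $\delta$. If a probability measure $\nu$ satisfies $\nu(B(y,r))\le r^\kappa$ for all $y$ and all $r\in[\delta,\delta^\epsilon]$, then for $n\ge|\log\delta|$,
$$\mathcal W_\beta(\mu^n*\nu,m_X)\le\delta^\epsilon+2\nu\{\mathrm{inj}\le\delta^\epsilon\}.$$

**(F6) Furstenberg's lemma** [Zi, §3.2]. Let $\mathbf H$ be a connected absolutely simple group over a local field of characteristic zero, and $V$ a rational representation. A probability measure on $\mathbb P(V)$ invariant under an unbounded Zariski-dense subgroup is carried by the $\mathbf H$-fixed points. This follows from the strongly irreducible case by projecting to each nontrivial irreducible summand.

### Three lemmas

**Lemma 2.1.** *Let $\mu$ be admissible. There are $\alpha\in(0,1]$ and $c,C_1>0$ such that for $x\ne y$,*
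$$\int\operatorname{dist}(gx,gy)^{-\alpha}d\mu^n(g)\ll1+e^{-cn}\big(\operatorname{dist}(x,y)^{-\alpha}+u(x)\big),\tag{2.1}$$
*and $|W_R|\le R^{C_1}$ for $R\ge2$.*

*Proof.* Let $D=\operatorname{dist}(x,y)$ and let $c_0>0$ be a small constant. If $D\le c_0$, write $y=\exp(\xi)x$ with $\|\xi\|\asymp D$. If $\|g\|D\le c_0|gx|^{-1}$, then $\operatorname{dist}(gx,gy)\asymp\|g\xi\|$. Otherwise
$$\operatorname{dist}(gx,gy)\ge D/\|g\|\ge c_0\|g\|^{-3}|x|^{-1}.$$
For small $\alpha$ and a large fixed $N$, (F1) therefore gives
$$\int\operatorname{dist}(gx,gy)^{-\alpha}d\mu^N(g)\le\tfrac12D^{-\alpha}+C_Nu(x).$$
Iterating and using (F2) proves (2.1).

Let $x\ne y$ lie in $W_R$. Average (F2) over $\Gamma x$, average (2.1) over $\Gamma(x,y)$, and let $n\to\infty$. This gives $u(x)\ll R$ and $\operatorname{dist}(x,y)^{-\alpha}\ll R^2$. So the points of $W_R$ are centres of disjoint balls of measure at least $R^{-C_1}$. ∎

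Call a sequence $(m_k)$ of probability measures *asymptotically $\Delta$-invariant* if $\|gm_k-m_k\|_{TV}\to0$ for each $g\in\Delta$.

**Lemma 2.2.** *Let $\Delta<G$ be Zariski dense, and let $(m_k)$ be an asymptotically $\Delta$-invariant sequence on $X$. Then $(m_k)$ is tight. If $m_k\to\omega$ weakly and $O$ is a finite $\Delta$-orbit, then $m_k(O)\to\omega(O)$.*

*Proof.* Take a symmetric, finitely supported, admissible measure $\eta$ on $\Delta$, with Markov operator $P$. Apply (F2) and Lemma 2.1 to $\eta$. Let $U$ be either the function $u$ on $X$ or the function $\sum_{o\in O}\operatorname{dist}(\cdot,o)^{-\alpha}$ on $X\setminus O$. In both cases $P^NU\le U/2+b$ for some $N$ and $b$.

For $T\ge1$ put $\varphi=\log(U+T)$. Jensen's inequality gives
$$P^N\varphi-\varphi\le\frac{b-U/2}{U+T}\le\frac bT-\frac14\mathbf 1_{\{U\ge T\}}.$$
For $g\in\Delta$, the function $D_g(x)=\varphi(gx)-\varphi(x)$ is bounded and satisfies $D_{g^{-1}}(gx)=-D_g(x)$. Hence $\int(D_g+D_{g^{-1}})\,dm_k\to0$, where we integrate over the domain of $U$. By symmetry of $\eta^N$, we get $\int(P^N\varphi-\varphi)\,dm_k\to0$. Thus $\limsup_k m_k\{U\ge T\}\le4b/T$, which proves both assertions. ∎

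For a place $v$ of a number field $K'\supset K$ above $p\le\infty$, let $|\cdot|_v$ extend the usual $|\cdot|_p$. Write $\|\cdot\|_v$ for the sup norm and its operator norm. Put $n_v=[K'_v:\mathbb Q_p]/[K':\mathbb Q]$. The Weil height is $h(t)=\sum_vn_v\log^+|t|_v$. The height of a vector or matrix is the largest height of an entry.

**Lemma 2.3.** *Suppose $K$ is a number field. There are constants $c_p\ge0$, almost all zero, such that $\|\lambda\|_v\le(2\|\lambda\|)^{c_p}$ for $\lambda\in\Lambda$ and $v\mid p$. In particular, $h(\lambda)\ll1+\log\|\lambda\|$.*

*Proof.* Since $\Lambda$ is finitely generated, only finitely many places of $K$ matter. If $\Lambda$ is cocompact, or if $G$ has higher rank [LMR], the word length of $\lambda$ is $O(1+\log\|\lambda\|)$ and we are done.

In the remaining case, take a $\Lambda$-invariant family of uniformly separated horoballs with cocompact complement in the symmetric space [GR], and a point $o$ outside them. Cut the geodesic from $o$ to $\lambda o$ into excursions in the horoballs and segments of length at most $1$ outside them. This writes $\lambda=\lambda_1\cdots\lambda_m$ with
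$$\sum_i(1+\log\|\lambda_i\|)\ll1+\log\|\lambda\|,$$
where each $\lambda_i$ lies in a fixed finite set or in one of finitely many unipotent groups $\Lambda\cap N$. The set $\log(\Lambda\cap N)$ lies in the $\mathbb Z$-span of a real basis of $\mathrm{Lie}(N)$ consisting of $K$-matrices. Since $\log$ and $\exp$ are polynomial here, $\|\lambda_i\|_v\le(2\|\lambda_i\|)^{O(1)}$. Multiplying these bounds finishes the proof. ∎

## 3. From concentration to almost invariant sets

The main work is the following closing theorem.

**Theorem 3.1.** *Let $\mu$ be admissible and assume (a), (b) or (c). For every $M\ge1$ there is a positive integer $k$ with the following property. If $n\ge k^2$, $|x|\le e^n$, and*
$$\mu^n*\delta_x\big(B(y,e^{-kn})\big)\ge e^{-n/k}\tag{3.1}$$
*for some $y$, then $\operatorname{dist}(x,W_{e^T})\le e^{-MT}$ for some integer $T\in[n,kn]$.*

Suppose this fails for some $M$. For each $k$ choose a counterexample $n=n_k$, $x=x_k$. We usually suppress the index $k$ and pass to subsequences freely. The symbols $O$ and $o$ now refer to $k\to\infty$, uniformly over the points and words under consideration. Assertions are meant for large $k$.

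A quantity is *moderate* if its size is at most $e^{O(n)}$. It is *negligible* if, for every $C$, its size is eventually at most $e^{-Cn}$. We write $a\approx b$ if the distance from $a$ to $b$ is negligible. For moderate elements of $G$, the Riemannian and matrix distances give the same relation $\approx$. If $a,b\in G$ are moderate and $a\Lambda\approx b\Lambda$, then $a\approx b\lambda$ for a moderate $\lambda\in\Lambda$.

It suffices to prove that, along a subsequence,
$$x\approx x'\quad\text{for some }x'\text{ with }|\Gamma x'|\le e^{O(n)}.\tag{3.2}$$
Indeed, $T=Cn$ with a large fixed integer $C$ then gives a contradiction.

**Proposition 3.2.** *Along a subsequence, there are a fixed countable dense subgroup $\Delta$ of $\Gamma$ and nonempty finite sets $A=A_k\subset X$ such that:*

1. *$|A|=e^{o(n)}$;*
2. *each $a\in A$ satisfies $a\approx gx$ for a moderate $g\in\Gamma$;*
3. *for each fixed $g\in\Delta$ there is an injection $\theta_g$ into $A$, defined on all but $o(|A|)$ points of $A$, with $\theta_ga\approx ga$.*

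*Proof.* **Step 1: choosing a time and a scale.** Let $\mu_0=(\delta_e+\mu)/2$ and $\nu_j=\mu_0^j*\delta_x$. We have $\mu_0^{2n}\ge\mu^n/(2n+1)$ and $n\ge k^2$. So (3.1) gives $\nu_{2n}(B(y,e^{-kn}))\ge e^{-2n/k}$.

For $0\le t\le kn/8$, put $r_t=e^{-kn+t}$ and $R_t=e^{-kn/2-t}$, so that $2r_t<R_t$. For a probability measure $\nu$, define
$$N_t(\nu)=\sup_{A_0}\Big(\sum_{a\in A_0}\nu(B(a,r_t))^2\Big)^{1/2}\le1,$$
where $A_0$ ranges over finite $R_t$-separated sets. For $t>kn/8$ put $N_t(\nu)=1$. Finally, let
$$N(\nu)=\sup_{t\ge0}e^{-t/k}N_t(\nu).$$
The bi-Lipschitz property gives $N_t(g\nu)\le N_{t+\log\|g\|}(\nu)$.

We have $N(\nu_0)\le1$ and $N(\nu_{2n})\ge e^{-2n/k}$. So the maximum of $e^{2i/k}N(\nu_i)$ over $0\le i\le2n$ is attained at some $i=j+1\ge1$. For this $j$,
$$N(\nu_{j+1})\ge e^{-2/k}N(\nu_j),\qquad N(\nu_{j+1})\ge e^{-2n/k}.$$
Choose $t$ and $A_0$ attaining $N(\nu_{j+1})$ up to a factor $e^{-1/k}$. Necessarily $t\le2n+1$. Put
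$$Z=e^{t/k}N(\nu_j),\qquad f_g(a)=\nu_j(g^{-1}B(a,r_t)),\qquad\bar f=\int f_g\,d\mu_0(g).$$
In $\ell^2(A_0)$ we have $\|f_g\|\le\|g\|^{1/k}Z$ and $\|\bar f\|\ge e^{-3/k}Z$. By the exponential moment,
$$\int\|f_g-\bar f\|^2d\mu_0\le\Big(\int\|g\|^{2/k}d\mu_0-e^{-6/k}\Big)Z^2=o(Z^2).$$
Also $\|\bar f\|=(1+o(1))Z$ and $\|\bar f\|\ge e^{-(2n+1)/k}$, so $Z\ge e^{-o(n)}$.

Let $f=f_e$. Since $\mu_0(\{e\})\ge1/2$, we have $\|f-\bar f\|=o(Z)$. Along a subsequence, $\|f_g-f\|=o(Z)$ for $\mu$-almost every $g$. Choose a countable dense subset $S_\infty$ of $\operatorname{supp}\mu$ consisting of such $g$, and let $\Delta=\langle S_\infty\rangle$.

**Step 2: near-maximality forces invariance.** Fix $g\in S_\infty$ and put $R'=R_t/(3\|g\|)$. Let $D$ be the set of $a\in A_0$ for which $g^{-1}a$ is at distance less than $R'$ from a point of $A_0$. That point is unique; call it $\theta a$. The map $\theta$ is injective, since $2\|g\|R'<R_t$, and $\theta a\approx g^{-1}a$.

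Modify $A_0$ as follows. Add $g^{-1}a$ for each $a\notin D$. Replace $\theta a$ by $g^{-1}a$ whenever $a\in D$ and $f_g(a)>f(\theta a)$. The resulting set is $R'$-separated, so it competes in the definition of $N_{t+\log(3\|g\|)}(\nu_j)$. Therefore
$$\sum_{a\in D}\max\{f_g(a)^2,f(\theta a)^2\}+\sum_{a\notin D}f_g(a)^2+\sum_{a\notin\theta D}f(a)^2\le(3\|g\|)^{2/k}Z^2.$$
Double this inequality and subtract $\|f_g\|^2+\|f\|^2=(2+o(1))Z^2$. Using $2\max(p,q)-p-q=|p-q|$ and $\|f_g^2-f^2\|_1=o(Z^2)$, we obtain
$$\sum_{a\in D}|f(a)^2-f(\theta a)^2|+\sum_{a\notin D}f(a)^2=o(Z^2).\tag{3.3}$$

**Step 3: level sets.** Put $A(\ell)=\{f^2>\ell\}$. Since $\sum f\le1$, we have $\sum\min(f^2,Z^4/4)\le Z^2/2$. Hence
$$\int_{Z^4/4}^\infty|A(\ell)|\,d\ell\ge(\tfrac12-o(1))Z^2.$$
The number of $a\in A(\ell)$ for which $\theta a$ is undefined or outside $A(\ell)$ has integral $o(Z^2)$, by (3.3). This remains true after summing over the first $i_k$ elements of $S_\infty$, if $i_k\to\infty$ slowly enough. So some nonempty $A=A(\ell)$ with $\ell>Z^4/4$ satisfies (3) for the inverses of all elements of $S_\infty$. Inverting and composing the partial injections gives (3) for all of $\Delta$.

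Each $a\in A$ has $\nu_j(B(a,r_t))\ge Z^2/2\ge e^{-o(n)}$. This proves (1). It also proves (2), because $\mu_0^j\{\|g\|>e^{Cn}\}\le e^{-n}$ for a suitable $C$. ∎

Given a finite set $S_0\subset\Delta$, let $F$ be the free group on $S_0$ and $\rho:F\to\Delta$ the natural homomorphism. Put $S=\{1\}\cup S_0\cup S_0^{-1}\subset F$.

**Lemma 3.3.** *Let $m\asymp n$. For all but $o(|A|^2)$ pairs $(a,b)\in A^2$, there are $a',b'\in A$ and at least $e^{-o(n)}|S|^m$ sequences $(s_1,\dots,s_m)\in S^m$ such that $w=\rho(s_m\cdots s_1)$ satisfies $wa\approx a'$ and $wb\approx b'$.*

*Proof.* Take $\theta_1=\mathrm{id}$ and $\theta_{s^{-1}}=\theta_s^{-1}$. Call a letter $s$ *legal* at $(a,b)$ if both $\theta_sa$ and $\theta_sb$ are defined. Call a pair a *boundary pair* if some letter is illegal there. There are $o(|A|^2)$ boundary pairs.

Run the following chain on $A^2$: draw $s\in S$ uniformly, replace it by $1$ if it is illegal, and apply $\theta_s\times\theta_s$. The kernel is symmetric, so the uniform measure is stationary. Let $V$ be the number of the first $m$ steps that start at a boundary pair. For a uniform starting pair, $\mathbb EV=o(n)$. By Markov's inequality, from all but $o(|A|^2)$ starting pairs we have $V=o(n)$ with probability at least $1/2$.

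Any particular sequence of letters used has probability at most $|S|^{V-m}$. So there are at least $\frac12|S|^{m-o(n)}$ legal sequences from such a pair. A proportion at least $|A|^{-2}=e^{-o(n)}$ of them have the same endpoint $(a',b')$. The errors of the individual steps are amplified by at most $e^{O(n)}$, so their sum is negligible. ∎

**Proof of Theorem 3.1 in case (c).** As in [KK], we use generators close to the identity. By [BG], $\Delta$ contains a dense free subgroup. So for any $\epsilon>0$ we can take $S_0$ to be a free pair with norms at most $e^\epsilon$.

Apply Lemma 3.3 with $m=\lceil n/\epsilon\rceil$. The points $a,a'$ have lifts $\tilde a,\tilde a'$ of norm at most $e^{Cn}$, with $C$ independent of $\epsilon$. Each resulting product satisfies $w\approx\tilde a'\lambda\tilde a^{-1}$ for some $\lambda\in\Lambda$ with $\|\lambda\|\le e^{(2C+2)n}$. There are at most $e^{C'n}$ such $\lambda$, with $C'$ independent of $\epsilon$.

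In a suitable basis, the products have entries of height $O(n)$ in a fixed number field. By Liouville's inequality, two products with the same $\lambda$ are equal. By Kesten's theorem, each element of $F$ arises from at most $(r|S|)^m$ sequences, where $r<1$ is absolute. Thus $e^{-o(n)}\le e^{C'n}r^{n/\epsilon}$, which is false for small $\epsilon$. ∎

## 4. A rational model

In §§4–5 we assume (a) or (b), so $K$ is a number field. Call a matrix over $K$ *tame* if its height is $O(n)$. Tameness is preserved by a bounded number of field operations. By Lemma 2.3, moderate elements of $\Lambda$ are tame. Liouville's inequality,
$$\big|\log|t|\big|\le[K:\mathbb Q]\,h(t)\qquad(t\in K^\times),$$
shows that tame matrices are moderate, and that tame matrices $p\approx p'$ are equal.

**Lemma 4.1.** *Let $c\in G$ be moderate. Let $(p_i)$ be a tame basis of $M_d(K)$, and suppose that $cp_ic^{-1}\approx p_i'$ with $p_i'$ tame. Then $c\approx q$ for a tame $q\in G_K$.*

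*Proof.* The linear map $\mathcal T$ defined by $\mathcal Tp_i=p_i'$ is tame, and it differs negligibly from conjugation by $c$. Fix a $K$-linear left inverse $\pi$ of $\mathrm{ad}:K^d\to M_d(K)$. Since $c\,\mathrm{ad}(\xi)c^{-1}=\mathrm{ad}(c\xi)$, the tame matrix $q=\pi\circ\mathcal T\circ\mathrm{ad}$ satisfies $q\approx c$.

For basis vectors $\xi,\xi'$, the vector $q[\xi,\xi']-[q\xi,q\xi']$ is tame and negligible, hence zero. So $qc^{-1}$ is an automorphism of $\mathfrak g$ close to the identity, and $q\in G$. ∎

The same formula gives an exact statement, valid for any $K$: if $c\in G$ conjugates a basis of $M_d(K)$ into $M_d(K)$, then $c\in G_K$.

From now on $S_0$ generates a Zariski-dense subgroup. Choose moderate lifts $\tilde a\in G$ of the points $a\in A$.

**Lemma 4.2.** *For all but $o(|A|^2)$ pairs $(a,b)$, we have $\tilde a^{-1}\tilde b\approx q$ for a tame $q\in G_K$.*

*Proof.* Apply Lemma 3.3 with $m=n$, and let $\mathcal E$ be the resulting set of products. Let $\eta$ be the image under $\rho$ of the uniform measure on $S$. Then $\eta^n(\mathcal E)\ge e^{-o(n)}$. For $w\in\mathcal E$ there are tame $\lambda_w,\lambda'_w\in\Lambda$ with
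$$w\approx\tilde a'\lambda_w\tilde a^{-1},\qquad w\approx w_*:=\tilde b'\lambda'_w\tilde b^{-1}.$$
So $c=\tilde a^{-1}\tilde b$ satisfies
$$c\,(\lambda'_w)^{-1}\lambda'_{w'}\,c^{-1}\approx\lambda_w^{-1}\lambda_{w'}\qquad(w,w'\in\mathcal E).\tag{4.1}$$

We claim that the matrices $(\lambda'_w)^{-1}\lambda'_{w'}$ have no common invariant subspace $U\subset\mathbb C^d$ of dimension $0<r<d$. Suppose they do. Then $U'=\lambda'_wU$ is independent of $w$. Let $\xi,\xi'\in\bigwedge^r\mathbb C^d$ be unit vectors representing $\tilde bU$ and $\tilde b'U'$. Since $w_*\xi$ is proportional to $\xi'$, we have $\|w_*\xi\|\,\|w_*^{-1}\xi'\|=1$. Hence
$$\min(\|w\xi\|,\|w^{-1}\xi'\|)\le2\qquad(w\in\mathcal E).$$
No nonzero decomposable vector is $G$-fixed. By compactness, the components of $\xi$ and $\xi'$ in the invariant complement of the fixed space are bounded below. So (F1) and the symmetry of $\eta$ give $\eta^n(\mathcal E)\ll e^{-c'n}$ for some $c'>0$. This contradiction proves the claim.

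By Burnside's theorem, products of at most $d^2$ of these matrices include a basis of $M_d(K)$. Multiply the corresponding relations (4.1) and apply Lemma 4.1. ∎

By Lemma 4.2, there are a moderate $g_0=\tilde a$, a set $A'\subset A$ of proportion $1-o(1)$, and tame $q_b\in G_K$ such that
$$b\approx g_0q_b\Lambda\qquad(b\in A').\tag{4.2}$$
Let $s\in S_0$. Whenever $b$ and $\theta_sb$ both lie in $A'$, there is a tame $\lambda\in\Lambda$ with
$$g_0^{-1}\rho(s)g_0\approx q_{\theta_sb}\,\lambda\,q_b^{-1}.$$
The right side is tame, so it does not depend on $b$. Call it $\tau(s)$. This defines a homomorphism $\tau=\tau_k:F\to G_K$ satisfying the exact relations $\tau(s)q_b\Lambda=q_{\theta_sb}\Lambda$. Put
$$\rho_k=g_0\tau g_0^{-1},\qquad m_k=\frac1{|A'|}\sum_{b\in A'}\delta_{q_b\Lambda}.$$
For each fixed $w\in F$, the matrix $\tau(w)$ is tame, and
$$\rho_k(w)\approx\rho(w),\qquad\|\tau(w)m_k-m_k\|_{TV}\to0.\tag{4.3}$$

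## 5. The model has bounded height

Fix $e_1=1,e_2,\dots,e_{d^2}\in F$ such that the $\rho(e_i)$ form a basis of $M_d(\mathbb F)$. By (4.3), the $\tau(e_i)$ form a basis of $M_d(K)$. Define
$$H=H_k=1+\max_{i,j,\ s\in S}h\big(\operatorname{tr}\tau(e_ise_j)\big).$$
So far we know only that $H=O(n)$.

**Proposition 5.1.** *Along a subsequence, $H$ is bounded.*

*Proof.* **Step 1: a good basis.** We show that in some basis of $\overline{\mathbb Q}^d$, the matrices $\tau(s)$, $s\in S$, have height $O(H)$.

The trace form is nondegenerate. Inverting its Gram matrix shows that left multiplication by $\tau(s)$ on $M_d(K)$ has height $O(H)$ in the basis $(\tau(e_i))$. It follows that the eigenvalues of $\tau(w)$ have height $O(H)$ for each fixed $w$.

A generic element of $\mathbf G$ has a simple eigenvalue, since root spaces are one-dimensional. Fix $w_0$ such that $\rho(w_0)$ has one. Then so does $\tau(w_0)$. The corresponding rank-one projector $p$ is a polynomial in $\tau(w_0)$ whose coefficients have height $O(H)$. The left ideal $M_d(\overline{\mathbb Q})p$ is isomorphic to $\overline{\mathbb Q}^d$ as a module. A basis of it chosen among the $\tau(e_i)p$ has the required property.

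**Step 2: vectors in general position.** Fix $\gamma\in F$ and let $t=t_k$ be an eigenvalue of $\tau(\gamma)$. Since the Killing form is preserved, $t^{-1}$ is also an eigenvalue. Choose eigenvectors $\xi^\pm$ for $t^{\pm1}$, of height $O(H)$ in the basis of Step 1.

Along a subsequence, the lines $\mathbb Cg_0\xi^\pm$ converge to lines $\ell^\pm$. There are $w_1,\dots,w_{2d-1}\in F$ such that any $d$ of the lines $\rho(w_i)\ell^+$ are independent, and likewise for $\ell^-$. Indeed, by irreducibility, each successive choice has only to avoid finitely many proper subvarieties of the connected group $\mathbf G$.

Put $\xi_i^\pm=\tau(w_i)\xi^\pm$. By (4.3), any $d$ of these vectors with the same sign form a basis. Let $\mathcal C$ be the list of coefficients of all the $\xi_i^\pm$ in all these bases. By Cramer's rule, its members have height $O(H)$.

Work in a number field $K'\supset K$ containing all these data. For each place $v$, let $b_v=\max_{z\in\mathcal C}\log^+|z|_v$, adding $\log d$ if $v$ is archimedean. Then
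$$\sum_vn_vb_v=O(H).\tag{5.1}$$
For every norm on $K'^d$ over $|\cdot|_v$, there is an index $i$ with
$$\big|\log\|\xi_i^+\|-\log\|\xi_i^-\|\big|\le b_v.\tag{5.2}$$
To see this, let $Q$ be the largest norm of the $4d-2$ vectors. Each of our bases contains a vector of norm at least $e^{-b_v}Q$. So at most $d-1$ vectors of each sign have smaller norm. Among the $2d-1$ indices, one has both norms in $[e^{-b_v}Q,Q]$.

**Step 3: norms attached to rational points.** For $v\mid p$ and a coset $z\in G_K/\Lambda$, define, in the original coordinates,
$$\|\xi\|_{z,v}=\sup_{q\in z}\ \|g_0q\|^{-c_p}\,\|q^{-1}\xi\|_v.$$
This is finite by Lemma 2.3, and it is a norm. Since $g_0\tau(w)q=\rho_k(w)g_0q$, we have
$$\big|\log\|\tau(w)\xi\|_{\tau(w)z,v}-\log\|\xi\|_{z,v}\big|\le c_p\log\|\rho_k(w)\|.\tag{5.3}$$

Put $\gamma_i=w_i\gamma w_i^{-1}$. By (4.3), there is a constant $C_0$ with $\log\|\rho_k(\gamma_i)\|\le C_0$ for all $i$. Define
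$$\varphi_i(z)=\log\|\xi_i^+\|_{z,v}-\log\|\xi_i^-\|_{z,v}.$$
As $\tau(\gamma_i)\xi_i^\pm=t^{\pm1}\xi_i^\pm$, inequality (5.3) gives
$$\varphi_i(\tau(\gamma_i)z)\le\varphi_i(z)-2(\log|t|_v-C_0c_p).\tag{5.4}$$

Fix an integer $J\ge1$. We claim that for large $k$, at all places simultaneously,
$$\log|t|_v\le C_0c_p+b_v/J.\tag{5.5}$$
By (5.2), one of the sets $Y_i=\{|\varphi_i|\le b_v\}$ has $m_k(Y_i)\ge1/(2d-1)$. If (5.5) fails, then (5.4) shows that the $2d$ sets $\tau(\gamma_i)^{jJ}Y_i$, for $0\le j<2d$, are disjoint. By (4.3), each has measure at least $1/(2d-1)-o(1)$, with an error independent of $v$. This is impossible, which proves the claim.

**Step 4: summing over places.** From (5.5) and (5.1) we get
$$h(t)\le C_0\sum_pc_p+O(H)/J.$$
Apply this to every eigenvalue of each of the finitely many elements $\gamma=e_ise_j$. Along a subsequence we obtain $H\le C+CH/J$ for large $k$, with $C$ independent of $J$. Taking $J\ge2C$ finishes the proof. ∎

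**Proposition 5.2.** *After a change of base point in $X$, we have $\Delta\subset G_K$. Moreover, there are a set $A'\subset A$ of proportion $1-o(1)$ and tame $q_a\in G_K$ with $a\approx q_a\Lambda$ for $a\in A'$. The measures $|A'|^{-1}\sum_{a\in A'}\delta_{q_a\Lambda}$ are asymptotically $\Delta$-invariant.*

*Proof.* Along the subsequence of Proposition 5.1, the numbers $\operatorname{tr}\rho_k(e_ise_j)\in K$ take finitely many values, by Northcott's theorem. They converge to $\operatorname{tr}\rho(e_ise_j)$, so eventually they equal it.

These traces determine left multiplication by the generators. Therefore the linear map $\mathcal T_k:\rho(e_i)\mapsto\rho_k(e_i)$ sends $\rho(w)$ to $\rho_k(w)$ for every $w$. It is an algebra automorphism of $M_d(\mathbb F)$, and it tends to the identity.

By Zariski density, $\mathcal T_k$ preserves $\mathbf G$, and hence $\mathrm{ad}\,\mathfrak g$. The induced automorphism $c_k$ of $\mathfrak g$ tends to the identity, so it lies in $G$. Since $\mathrm{ad}\,\mathfrak g$ generates $M_d(\mathbb F)$, the map $\mathcal T_k$ is conjugation by $c_k$. Thus $\rho(F)$ is conjugate in $G$ to the subgroup $\tau_k(F)$ of $G_K$.

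In particular $\rho(F)$ has traces in $K$. This holds for every finite $S_0\subset\Delta$ generating a Zariski-dense subgroup, so all of $\Delta$ has traces in $K$.

Fix one such $S_0$. A change of base point replaces $\Lambda$ and $G_K$ by conjugates, so we may assume $\rho(F)\subset G_K$. For $g\in\Delta$, all the numbers $\operatorname{tr}(g\rho(e_i))$ lie in $K$. Hence $g\in G_K$.

Now repeat §4 with the new base point. We have $g_0\tau(e_i)g_0^{-1}\approx\rho(e_i)$, so Lemma 4.1 shows that $g_0$ is negligibly close to a tame element of $G_K$. Absorbing this element into (4.2) gives the required $q_a$. Finally, let $g\in\Delta$ and suppose $a,\theta_ga\in A'$. Then $gq_a\approx q_{\theta_ga}\lambda$ for a tame $\lambda\in\Lambda$. Both sides are tame, hence equal. This gives asymptotic invariance. ∎

## 6. Almost invariant measures on rational points

In Propositions 6.1 and 6.2 we do not assume that $K$ is a number field. Consider embeddings $\sigma:K\to E$, where $E$ is $\mathbb C$ or a finite extension of some $\mathbb Q_p$. Call $\sigma$ *exceptional* if $\sigma(\Lambda)$ is unbounded and $\sigma$ is neither the inclusion $K\subset\mathbb C$ nor its complex conjugate.

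**Proposition 6.1.** *Suppose an exceptional embedding exists. Let $\Delta\subset G_K$ be Zariski dense in $G$, and let $(m_k)$ be an asymptotically $\Delta$-invariant sequence of probability measures on $G_K/\Lambda\subset X$. Then $\limsup_k m_k(O)>0$ for some finite $\Delta$-orbit $O$.*

*Proof.* By Lemma 2.2 we may assume that $m_k$ converges to a $\Delta$-invariant probability measure $\omega$. An atom of $\omega$ has finite orbit, and then Lemma 2.2 finishes the proof. Otherwise $\omega=m_X$ by (F3). We show that this is impossible.

Let $\sigma:K\to E$ be exceptional. Both $\sigma(\Lambda)$ and $\sigma(\Delta)$ are Zariski dense in the $E$-group $\mathbf G^\sigma$.

We use the following construction twice. Let $\Omega$ be a compact metric space with commuting actions of $\Delta$ on the left and $\Lambda$ on the right. Suppose that $\zeta:G_K\to\mathrm{Prob}(\Omega)$ satisfies $\zeta(\gamma q\lambda)=\gamma\zeta(q)\lambda$. The image of $\delta_q\otimes\zeta(q)$ in $(G\times\Omega)/\Lambda$ depends only on $q\Lambda$. Integrate it against $m_k$ and take a weak limit. The limit is a $\Delta$-invariant probability measure projecting to $m_X$. Its disintegration is a measurable map $\Phi:G\to\mathrm{Prob}(\Omega)$ with
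$$\Phi(\gamma g\lambda)=\gamma\Phi(g)\lambda\qquad(\gamma\in\Delta,\ \lambda\in\Lambda,\ \text{a.e. }g).\tag{6.1}$$

**Case 1: $\sigma(\Delta)$ is bounded.** Let $Q=\mathrm{GL}_d(E)$, let $B$ be its upper triangular subgroup, and let $\Omega=Q/B$. Let $\Delta$ act trivially on $\Omega$, and put $z\cdot\lambda=\sigma(\lambda)^{-1}z$. The bounded group $\sigma(\Delta)\subset Q$ preserves a probability measure $\zeta_0$ on $Q/B$. Taking $\zeta(q)=\sigma(q)^{-1}\zeta_0$, we obtain
$$\Phi(\gamma g\lambda)=\sigma(\lambda)^{-1}\Phi(g).$$

Since $B$ is amenable, it carries probability measures $\beta_i$ with $\|b\beta_i-\beta_i\|_{TV}\to0$ for all $b\in B$. Take a Borel section $\iota:\Omega\to Q$ and a probability density $\phi$ on $Q$. The densities $p_i(z)=\delta_{\iota(z)}*\beta_i*\phi$ satisfy
$$\|a\,p_i(z)-p_i(az)\|_1\to0\qquad(a\in Q,\ z\in\Omega).\tag{6.2}$$

Let $Y=(G\times Q)/\Lambda$, where $(g,a)\lambda=(g\lambda,\sigma(\lambda)^{-1}a)$. The group $G$ acts on $Y$ through the first coordinate and preserves the natural measure. Identify $Y$ with $\mathcal D\times Q$, for a fundamental domain $\mathcal D\subset G$. Define probability densities on $Y$ by
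$$f_i(g,\cdot)=\int p_i(z)\,d\Phi(g)(z)\qquad(g\in\mathcal D).$$
For $\gamma\in\Delta$ and $g\in\mathcal D$, write $\gamma g=g'\lambda$ with $g'\in\mathcal D$. Then $\gamma(g,a)=(g',\sigma(\lambda)a)$ and $\Phi(g')=\sigma(\lambda)\Phi(g)$. So (6.2) and dominated convergence give $\|\gamma f_i-f_i\|_1\to0$.

Thus the vectors $\sqrt{f_i}\in L^2(Y)$ are almost $\Delta$-invariant. By (F4), there is an asymptotically $G$-invariant sequence of probability densities on $Y$. Push these forward to $(G\times\mathbb P(E^d))/\Lambda$ by $(g,a)\mapsto(g,a\ell_0)$, for a fixed line $\ell_0$. They are tight by Lemma 2.2, so they have a $G$-invariant probability measure as a limit point.

The lift of that measure to $G\times\mathbb P(E^d)$ is the product of a Haar measure and a $\sigma(\Lambda)$-invariant probability measure. This contradicts (F6).

**Case 2: $\sigma(\Delta)$ is unbounded.** Take $\Omega=\mathbb P(M_d(E))$, with left and right multiplication through $\sigma$, and $\zeta(q)=\delta_{[\sigma(q)]}$.

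*The measures $\Phi(g)$ are Dirac masses in $\mathrm{PGL}_d(E)$.* The image of a matrix is unchanged by invertible right multiplication. Pushing $\Phi(g)$ forward by the image map and integrating over $X$ therefore gives a $\sigma(\Delta)$-invariant probability measure on the nonzero subspaces of $E^d$. By (F6), it is carried by $E^d$ itself. So $\Phi(g)$ is carried by $\mathrm{PGL}_d(E)$.

Let $a,a'$ be independent with law $\Phi(g)$. The law of $a'a^{-1}$ depends only on $g\Lambda$, and its average over $X$ is invariant under conjugation by $\sigma(\Delta)$. By (F6) and Schur's lemma, $a=a'$ almost surely. We may thus regard $\Phi$ as a map $G\to\mathrm{PGL}_d(E)$.

*The map $\Phi$ is a translate of a homomorphism.* For $z\in G$ put $\Psi_z(g\Lambda)=\Phi(zg)\Phi(g)^{-1}$. Let $G'$ be the set of $z$ for which $\Psi_z$ is almost everywhere equal to a constant $\psi(z)$. Then $G'$ is a subgroup containing $\Delta$, and $\psi$ is a homomorphism on it.

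Choose $\gamma\in\Delta$ with unbounded powers. It is mixing on $X$ by the Howe–Moore theorem. We use the following fact: if $V$ is a finite-dimensional $E$-space, $\mathcal T\in\mathrm{GL}(V)$, and $f:X\to V$ is measurable with $f(\gamma x)=\mathcal Tf(x)$, then $f$ is almost everywhere constant.

To prove the fact, we may assume that the support of the law $\nu$ of $f$ spans $V$. Take small neighbourhoods $U_i$ of a basis in this support, and a compact set whose complement has measure less than $\min_i\nu(U_i)$. Since $\nu$ is $\mathcal T$-invariant, every $\mathcal T^jU_i$ meets the compact set. Hence $\{\mathcal T^j:j\in\mathbb Z\}$ is bounded and preserves a norm. For this norm, $\|f(x)-f(y)\|$ is invariant under $\gamma\times\gamma$, hence constant. It takes arbitrarily small values with positive probability, so it is zero.

If $z$ commutes with $\gamma$, then $\Psi_z(\gamma x)=\sigma(\gamma)\Psi_z(x)\sigma(\gamma)^{-1}$. Applying the fact in a faithful linear representation of $\mathrm{PGL}_d(E)$ shows that $z\in G'$. In particular, $G'$ contains a nontrivial one-parameter subgroup, taken from the Zariski closure of $\langle\gamma\rangle$. The $\Delta$-conjugates of its tangent vector span $\mathfrak g$ over $\mathbb R$. Therefore $G'=G$.

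The homomorphism $\psi:G\to\mathrm{PGL}_d(E)$ is measurable, hence continuous. The function $\psi(g)^{-1}\Phi(g)$ is almost everywhere invariant under each left translation, hence constant. By (6.1), after conjugating $\psi$ we have $\psi(\lambda)=[\sigma(\lambda)]$ for $\lambda\in\Lambda$.

*Conclusion.* The group $G$ is connected and $\psi$ is nontrivial, so $E=\mathbb C$. Let $\mathfrak g^\sigma$ be the complex Lie algebra obtained by applying $\sigma$ to the structure constants. The group $\mathrm{Aut}(\mathfrak g^\sigma)$ embeds as an algebraic subgroup of $\mathrm{PGL}_d(\mathbb C)$, and it contains $\psi(G)$ by Borel density.

So $d\psi$ gives a nonzero homomorphism $\mathfrak g\otimes_{\mathbb R}\mathbb C\to\mathfrak g^\sigma$ intertwining each $\lambda$ with $\sigma(\lambda)$. The simple factors of the source have dimension $d$, so one of them maps isomorphically onto $\mathfrak g^\sigma$. Hence either $\sigma(\operatorname{tr}\lambda)=\operatorname{tr}\lambda$ for all $\lambda$, or $\sigma(\operatorname{tr}\lambda)=\overline{\operatorname{tr}\lambda}$ for all $\lambda$. The traces generate $K$, so $\sigma$ is not exceptional. This is a contradiction. ∎

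**Proposition 6.2.** *Suppose there is no exceptional embedding. Then $K$ is a number field and $\Lambda$ is arithmetic. If $\Delta$ and $(m_k)$ are as in Proposition 6.1, then for every $q\in G_K$ the $\Delta$-orbit of $q\Lambda$ has at most $e^{O(1+h(q))}$ points.*

*Proof.* The first assertion is the usual arithmeticity criterion, whose proof we recall. If a trace $t$ were transcendental, some embedding $K\to\mathbb C$ would send it to a number of modulus greater than $\max(d,|t|)$. That embedding would be exceptional. So $K$ is a number field.

Put $\Lambda_0=G\cap\mathrm{GL}_d(\mathcal O_K)$. A Zariski-dense subgroup of $G_K$ that is bounded at every finite place has integral traces. Pairing with a basis of $M_d(K)$ contained in the subgroup shows that its entries have bounded denominators. So it has a finite orbit through the module $\mathcal O_K^d$, and a subgroup of finite index lies in $\Lambda_0$. This applies to $\Lambda$.

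At any archimedean place other than the given one, the eigenvalues of elements of $\Lambda$ have modulus $1$ and are stable under inversion. The traces are therefore real, so the place is real. There $\Lambda$ preserves a positive definite form, and hence so does $\mathbf G$. Thus $\Lambda_0$ is an arithmetic lattice commensurable with $\Lambda$.

Now let $\sigma$ be a non-archimedean embedding, and let $\zeta_0$ be a $\sigma(\Lambda)$-invariant probability measure on $\mathbb P(E^d)$. Any limit point of $\int\sigma(q)\zeta_0\,dm_k(q\Lambda)$ is $\sigma(\Delta)$-invariant. By (F6), $\sigma(\Delta)$ is bounded. So $\Delta\cap\Lambda_0$ has finite index in $\Delta$.

Given $q$, choose a positive integer $N\le e^{O(1+h(q))}$ such that $Nq$ and $Nq^{-1}$ are integral. The congruence subgroup $\Lambda_0(N^2)$ has index at most $N^{O(1)}$, and $q^{-1}\Lambda_0(N^2)q\subset\Lambda_0$. The bound on the orbit follows. ∎

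**Proof of Theorem 3.1 in cases (a) and (b).** Apply Proposition 6.1 or 6.2 to the measures of Proposition 5.2. In either case, along a subsequence, there is $a\in A'$ such that the $\Delta$-orbit of $q_a\Lambda$ has at most $e^{O(n)}$ points. Since $\Delta$ is dense in $\Gamma$, this finite set is a $\Gamma$-orbit. By Proposition 3.2(2), we have $gx\approx a\approx q_a\Lambda$ for a moderate $g\in\Gamma$. So $x'=g^{-1}q_a\Lambda$ satisfies (3.2). ∎

## 7. Proofs of the main results

### Proof of Theorem A

First assume the centre is trivial. Take $\alpha$ and $C_1$ from Lemma 2.1, put $M=(C_1+1)/\alpha$, and take $k$ from Theorem 3.1. From now on $k$ is fixed, and implied constants are independent of $x$ and of the integer $l\ge k^2$. With $C$ sufficiently large, let
$$m_1\ge C\Big(\log|x|+\log^+\frac1{\operatorname{dist}(x,W_{e^{kl}})}\Big),\qquad m_2=\lceil Cl\rceil.$$

Let $g$ have law $\mu^{m_1}$. By (F2), $\mathbb Eu(gx)\ll1$, so $\mathbb P(|gx|>e^l)\ll e^{-cl}$. By (2.1), $\mathbb E\operatorname{dist}(gx,gw)^{-\alpha}\ll1$ for every $w\in W_{e^{kl}}$. The sets $W_{e^T}$ are $\Gamma$-invariant, so for $l\le T\le kl$,
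$$\mathbb P\big(\operatorname{dist}(gx,W_{e^T})\le e^{-MT}\big)\ll e^{C_1T-\alpha MT}=e^{-T}.$$
Outside these events, Theorem 3.1 shows that $\mu^l*\delta_{gx}$ gives mass less than $e^{-l/k}$ to every ball of radius $e^{-kl}$. Hence $\nu_1=\mu^{l+m_1}*\delta_x$ satisfies, for some $c_1>0$,
$$\sup_y\nu_1(B(y,e^{-kl}))\ll e^{-c_1l},\qquad\nu_1(u)\ll1.$$

Let $\nu=\mu^{m_2}*\nu_1$. By the Cauchy–Schwarz inequality,
$$\nu(B(y,r))^2\le\iint\mu^{m_2}\{g:\operatorname{dist}(gz,gz')<2r\}\,d\nu_1(z)\,d\nu_1(z').$$
Pairs at distance less than $e^{-kl}$ contribute $O(e^{-c_1l})$. By (2.1), the other pairs contribute $O(r^\alpha)$. Together with (F2), this gives
$$\nu(B(y,r))^2\ll e^{-c_1l}+r^\alpha,\qquad\nu\{\mathrm{inj}\le r\}\ll r^c.\tag{7.1}$$

If $G$ has nontrivial centre $Z(G)$, apply the above on $G/\Lambda Z(G)$. The bounds (7.1) lift to the finite cover $X$. The preimage of an orbit with at most $R$ points lies in $W_{|Z(G)|R}$, so only the constants change.

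For large $l$, the measure $\nu$ satisfies the hypothesis of (F5) with $\kappa=\alpha/4$ and $\delta=e^{-c_1l/\alpha}$. So there is $c_2>0$ such that
$$\mathcal W_\beta(\mu^{n'}*\nu,m_X)\ll e^{-c_2l}\qquad\text{for all }n'\ge c_1l/\alpha.$$
Taking $l=\lceil C'\log R\rceil$ with $C'$ large proves the theorem. ∎

### Proof of Theorem B

We may assume the centre is trivial. Let $\Delta$ be a Zariski-dense subgroup with distinct finite orbits $O_1,O_2,\dots$, and choose the base point in $O_1$. Then $\Delta\cap\Lambda$ has finite index in $\Delta$.

If $g\Lambda$ has finite orbit, then $\Delta\cap\Lambda\cap g\Lambda g^{-1}$ has finite index in $\Delta$, so it spans $M_d(K)$. By the remark after Lemma 4.1, $g\in G_K$. Thus $\Delta\subset G_K$, and every $O_k$ lies in $G_K/\Lambda$.

The uniform measures $m_k$ on $O_k$ are $\Delta$-invariant, and $m_k(O)\to0$ for each fixed finite orbit $O$. By Proposition 6.1 there is no exceptional embedding. By Proposition 6.2, $\Lambda$ is arithmetic. ∎

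### Proof of Corollary C

(1) Take $R=e^{n/L-\operatorname{dist}(x,x_0)}$ in Theorem A. If $R<2$, use the trivial bound $\mathcal W_\beta\le2$.

For the pathwise statement, assume $m_X(f)=0$ and let $P$ be the Markov operator. The function $\varphi=\sum_{n\ge0}P^nf$ satisfies $\varphi-P\varphi=f$ and $|\varphi|\ll1+\operatorname{dist}(\cdot,x_0)$. Put $y_j=g_j\cdots g_1x$. By (F2), $\sup_j\mathbb E\varphi(y_j)^2<\infty$. We have
$$\sum_{j<N}f(y_j)=\varphi(y_0)-\varphi(y_N)+\sum_{j=1}^N\big(\varphi(y_j)-P\varphi(y_{j-1})\big).$$
The last sum is a martingale whose increments are bounded in $L^2$. Since $\sum_{j\ge2}1/(j\log^2j)<\infty$, martingale convergence and Kronecker's lemma show that it is $o(\sqrt N\log N)$ almost surely. The same summability gives this bound for $\varphi(y_N)$.

(2) By Theorem B, all the sets $W_R$ lie in one finite set, which does not contain $x$. Apply Theorem A.

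(3) Choose an admissible $\mu$ carried by a countable dense subset of $S$. For $y\in B(x_0,\log r^{-1})$, the Lipschitz function $f=\max(0,r-\operatorname{dist}(\cdot,y))$ has $m_X(f)\ge r^{O(1)}$. By (1), $\mu^n*\delta_x(f)>0$ in the stated range of $n$. So $S^nx$ meets $B(y,r)$. ∎
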